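# Host's equidistribution theorem on nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ and $B$ be endomorphisms of a compact nilmanifold with multiplicatively independent eigenvalues, and let $\mu$ be an $A$-ergodic measure with positive entropy on the factor tori. Under ergodicity and hyperbolicity assumptions on the maximal torus factor, we prove that $\mu$-almost every point is equidistributed under $B$. The nilmanifold is arbitrary, and the maps need not commute or be diagonalizable. We also show that a nilsequence sampled along $\lfloor 2^ns\rfloor$ keeps its mean for almost every $s$ in the middle-third Cantor set.

## 1. Introduction

This paper concerns orbits of an endomorphism of a nilmanifold that start at a point typical for a second endomorphism. Throughout, $X=N/\Lambda$ is the quotient of a connected, simply connected nilpotent Lie group by a lattice, and $m_X$ is its Haar probability measure. An *endomorphism* of $X$ is the map induced by an automorphism of $N$ that sends $\Lambda$ into itself. Its *eigenvalues* are its eigenvalues on the Lie algebra of $N$. Every endomorphism descends to the maximal torus factor $T=N/[N,N]\Lambda$.

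On the circle the answer is Host's theorem. Host proved it for coprime bases, Lindenstrauss weakened that condition, and Hochman and Shmerkin removed it.

**Theorem A** ([Ho1, Li, HS]). *Let $a,b\ge2$ be multiplicatively independent integers, and let $\mu$ be an ergodic $\times a$-invariant measure on $\mathbb R/\mathbb Z$ of positive entropy. Then $(b^nx)$ is equidistributed for $\mu$-almost every $x$.*

This is the pointwise strengthening of the Rudolph–Johnson theorem on jointly invariant measures. The latter has a counterpart on nilmanifolds.

**Theorem B** (Wang [Wa]). *An ergodic measure for a $\mathbb Z^r$-action by automorphisms of $X$ is $m_X$, unless, up to finite index, there is a non-trivial algebraic factor on which the action is virtually cyclic or the measure has zero entropy.*

Our aim is to prove the counterpart of Theorem A. To our knowledge, this has remained open on general nilmanifolds. It is not a formal consequence of the toral case, because an orbit of an endomorphism can be equidistributed in $T$ without being equidistributed in $X$ (see §2.1).

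### 1.1. Horizontal entropy

By a *factor torus* we mean a quotient of $T$ by a subtorus.

**Definition.** An $A$-invariant ergodic probability measure $\mu$ on $X$ has *positive horizontal entropy* if, for every $q\ge1$, each $A^q$-ergodic component of $\mu$ projects to a measure of positive entropy on each non-trivial $A^q$-invariant factor torus.

If no power of $A$ preserves a proper non-trivial subtorus of $T$, this just says that the projection of $\mu$ to $T$ has positive entropy.

### 1.2. Statement of the main result

**Theorem 1.1.** *Let $A$ and $B$ be endomorphisms of a nilmanifold $X$. Assume that*

1. *no eigenvalue of $B$ on $T$ is a root of unity;*
2. *$A$ is hyperbolic on $T$, or $B$ is expanding on $T$;*
3. *if $\alpha$ is an eigenvalue of $A$ and $\beta$ is an eigenvalue of $B$ with $|\beta|>1$, then $\beta^p\ne\alpha^q$ for all integers $p\geq1$ and $q\in\mathbb Z$.*

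*Let $\mu$ be an $A$-invariant ergodic probability measure of positive horizontal entropy. Then for $\mu$-almost every $x$,*
$$\frac1M\sum_{n<M}\delta_{(A^nx,\,B^nx)}\longrightarrow\mu\otimes m_X$$
*in the weak-$*$ topology. In particular, $(B^nx)$ is equidistributed in $X$.*

*If $A$ and $B$ commute, positive entropy is needed only on the factor tori invariant under both $A^q$ and $B^q$.*

Assumption (1) is necessary, and (3) is the analogue of multiplicative independence. Assumption (2) is needed by our method. It concerns only $T$, so both maps may have neutral directions in $[N,N]$. We do not know whether (2) can be removed, or whether it suffices to assume (3) on $T$.

### 1.3. The case of a torus

Higher-dimensional versions of Theorem A were obtained under coprimality conditions by Meiri [Me], Meiri and Peres [MP], and Host [Ho2]. Hochman has a version without coprimality, described in [H2, §1.4]. It allows non-commuting matrices when $B$ is totally irreducible and satisfies expansion assumptions. On the circle, Algom [Al] proved the joint equidistribution of $(a^nx,b^nx)$ when $b>a$.

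For tori, Theorem 1.1 overlaps with these results. Its proof does not rely on them, since our induction needs a stronger, weighted statement at every level.

### 1.4. Consequences

Integrating the conclusion of Theorem 1.1 gives a rigidity statement for maps that need not commute or be invertible.

**Corollary 1.2.** *Under the assumptions of Theorem 1.1, if $\mu$ is also $B$-invariant, then $\mu=m_X$.*

The proposition behind Theorem 1.1 also strengthens Theorem A itself. Call $u(m)=F(\exp(mv)y)$ a *nilsequence*, where $F\in C(X)$, $y\in X$ and $v\in\operatorname{Lie}(N)$.

**Theorem 1.3.** *Let $a\ge2$ be an integer, and let $b>1$ be real with $\log b/\log a$ irrational. Let $\mu$ be a measure on $[0,1)$ that is invariant, ergodic and of positive entropy for $s\mapsto as \bmod 1$. Then for every nilsequence $u$ and $\mu$-almost every $s$,*
$$\lim_{M\to\infty}\frac1M\sum_{n<M}u(\lfloor b^ns\rfloor)=\lim_{M\to\infty}\frac1M\sum_{m<M}u(m).$$

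Polynomial phases are nilsequences. So, for example, $\sqrt2\,\lfloor2^ns\rfloor^2$ is equidistributed modulo one for almost every $s$ with respect to the Cantor measure.

### 1.5. Idea of the proof

Expand $x$ in base $A$. At time $n$, forget the digits from slightly before the last position that $B^n$ can resolve. This replaces $f(B^nx)$ by an average of translates of $f$, and a martingale argument shows that the time average is unchanged. This step, and the use of independence to randomize the scale of the translations, are due to Hochman and Shmerkin [HS] and Hochman [H1].

On a torus, with $f$ a character, the modulus of the average of translates does not depend on the point $B^nx$. On a nilmanifold it does. However, if $f$ has a central character, the squared modulus is a function on a smaller nilmanifold, and its integral is controlled by matrix coefficients. This use of the Cauchy–Schwarz inequality is a technique of He, Lakrec and Lindenstrauss [HLL, §4], who applied it to random walks.

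Here the new test function is itself random, since it depends on the digits of $x$. The smaller nilmanifold may moreover read those digits at a different speed, or in the opposite direction. We therefore prove by induction that the orbit is uncorrelated with the digits read at *any* non-zero speed.

## 2. Examples

### 2.1. The Heisenberg nilmanifold

Let $N=\mathbb R^3$ with product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$, and let $\Lambda=\mathbb Z^3$. For an integer $a\geq2$ put $\Delta_a(x,y,z)=(ax,ay,a^2z)$. Let $\lambda_0,\lambda_1,\dots$ be independent and uniform in $\{0,\dots,a-1\}^2\times\{0\}$, and let $\mu_a$ be the law of
$$\lim_{n\to\infty}\Delta_a^{-n}(\lambda_{n-1})\cdots\Delta_a^{-1}(\lambda_0)\,\Lambda .$$
Such self-similar constructions go back to Strichartz [St].

The measure $\mu_a$ is invariant and ergodic under every power of $\Delta_a$, and it projects to Haar measure on $T$. Its entropy is at most $2\log a$, whereas that of $m_X$ is $4\log a$. Thus the $\Delta_a$-orbit of a $\mu_a$-typical point is equidistributed in $T$ but not in $X$.

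By Theorem 1.1, a $\mu_2$-typical point is equidistributed in $X$ under $\Delta_3$, under $(x,y,z)\mapsto(3x,5y,15z)$, and under every invertible endomorphism that is hyperbolic on $T$.

### 2.2. A non-example

On $\mathbb R^2/\mathbb Z^2$ take $A(x,y)=(y,2x)$ and $B(x,y)=(3x,3y)$. The average $\mu$ of the Haar measures on the two coordinate circles is $A$-ergodic. It has positive entropy on the whole torus, which is the only non-trivial $A$-invariant factor torus. Yet typical $B$-orbits stay on the two circles. This is why powers of $A$ appear in the definition of horizontal entropy.

## 3. The setup

We identify simply connected nilpotent Lie groups with their Lie algebras through the exponential map. Homomorphisms are then linear, and connected subgroups are subalgebras.

### 3.1. Digit processes

Let $G$ be such a group and let $A\in\operatorname{Aut}(G)$. A *digit process in base $A$* is a stationary ergodic sequence $(x_k)_{k\in\mathbb Z}$ in a compact subset of $G$ whose *digits*
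$$\lambda_k=x_{k+1}^{-1}A(x_k)$$
lie in a finite set. We realize it on the space $\Omega$ of all such sequences, with shift $\sigma$ and law $\mathbb P$. The reversed sequence $(x_{-k})$ is a digit process in base $A^{-1}$, with digits $A^{-1}(\lambda_{-k-1}^{-1})$.

Let $G^u$ be the subgroup of those $u$ for which $A^{-j}u$ tends to the identity as $j\to+\infty$. Let $\mathcal P_k$ be the $\sigma$-algebra generated by $(\lambda_j)_{j<k}$, and let $\mathcal F_k$ be generated by $\mathcal P_k$ and the coset $G^ux_k$. Since $x_{k+1}=A(x_k)\lambda_k^{-1}$, the $\sigma$-algebra $\mathcal F_{k+1}$ is generated by $\mathcal F_k$ and $\lambda_k$. Two sequences in the same atom of $\mathcal F_k$ satisfy
$$x_j'x_j^{-1}=A^{j-k}(x_k'x_k^{-1})\in G^u\qquad(j\le k).\tag{3.1}$$
Letting $k\to+\infty$, we see that the $\mathcal F_k$ separate points, so they generate the Borel $\sigma$-algebra.

Write $\mathbb P_\omega$ for the conditional measures given $\mathcal F_0$, and put
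$$w(\omega,\omega')=x_0(\omega')x_0(\omega)^{-1}.$$
Let $\nu$ be the law of $w(\omega,\omega')$ under $d\mathbb P_\omega(\omega')\,d\mathbb P(\omega)$. Let $W^+\subset G^u$ be the smallest connected $A$-invariant subgroup of full $\nu$-measure. Let $W^-$ be the corresponding group for the reversed process.

**Lemma 3.1.** *Every proper connected $A$-invariant subgroup $K$ of $W^+$ has $\nu(K)=0$.*

*Proof.* For $k\ge0$, let $p_k(\omega)$ be the mass that the conditional measure given $\mathcal F_k$ at $\omega$ assigns to $\{\omega':x_0(\omega')\in Kx_0(\omega)\}$. By (3.1), $p_k=p_0\circ\sigma^k$.

Each $\mathbb P_\omega$ charges only countably many cosets $Kx_0$. Applying martingale convergence to each of them gives $p_k\to1$ almost surely on $\{p_0>0\}$. If $\nu(K)=\mathbb E p_0$ were positive, the ergodic theorem would then give $\mathbb Ep_0=1$. This contradicts the minimality of $W^+$. ∎

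### 3.2. Entropy

We will use the following consequence of Fano's inequality.

**(F)** Let $\xi$ be a random point of a compact metric space, and let $\mathcal Q$ be a finite partition whose boundaries are null for the law of $\xi$. For each $\epsilon>0$ there is $\eta>0$, depending only on $\epsilon$, $\mathcal Q$ and that law, such that $H(\mathcal Q(\xi)\mid\mathcal A)\le\epsilon$ whenever the $\sigma$-algebra $\mathcal A$ determines $\xi$ up to distance $\eta$.

The next lemma is a form of the principle that neutral directions carry no entropy [LY].

**Lemma 3.2.** *We have $H(\lambda_0\mid\mathcal F_0)=H(\lambda_0\mid\mathcal P_0)$. Consequently the mutual information of $(\lambda_0,\dots,\lambda_{n-1})$ and $\mathcal F_0$ is $o(n)$.*

*Proof.* Fix $\epsilon>0$. Choose a finite partition $\mathcal Q$ of $G^u\backslash G$ with null boundaries such that
$$H(\lambda_0\mid\mathcal P_0\vee\mathcal Q(G^ux_0))\le H(\lambda_0\mid\mathcal F_0)+\epsilon.$$
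Let $\mathcal R$ be a finite partition of $\Omega$ that determines $x_0$ up to a small error.

Suppose that $k\ge0$ and that two sequences lie in the same atom of $\mathcal P_k\vee\mathcal R$. Then $v=x_0'x_0^{-1}$ is small, and $A^jv=x_j'x_j^{-1}$ is bounded for $j\le0$. Hence $v=v_u+v_e$, where $v_u\in G^u$ and $v_e$ is a sum of eigenvectors with eigenvalues of modulus one. In particular $A^kv_e$ is small, uniformly in $k$.

The vectors with bounded backward orbit form a subalgebra in which $G^u$ is an ideal. Therefore $G^ux_k'=G^u(A^kv_e)x_k$, and this coset is close to $G^ux_k$. By (F), if $\mathcal R$ is fine enough, then $H(\mathcal Q(G^ux_k)\mid\mathcal P_k\vee\mathcal R)\le\epsilon$ for all $k\geq0$. Thus
$$nH(\lambda_0\mid\mathcal P_0)\le H(\mathcal R)+\sum_{0\le k<n}H(\lambda_k\mid\mathcal P_k\vee\mathcal R)\le H(\mathcal R)+n\bigl(H(\lambda_0\mid\mathcal F_0)+2\epsilon\bigr).$$
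This proves the equality, the opposite inequality being trivial. The mutual information equals $H(\lambda_0,\dots,\lambda_{n-1})-nH(\lambda_0\mid\mathcal F_0)$, so it is $o(n)$. ∎

Next we show that an algebraic eigenform cannot vanish on $W^\pm$ if it carries entropy. This is related to the entropy inequality of Einsiedler and Lindenstrauss [EL].

**Lemma 3.3.** *Let $\ell:G\to\mathbb C$ be a homomorphism with $\ell\circ A=\alpha\ell$ and $|\alpha|\ne1$. Suppose that $\alpha$ and the values of $\ell(\lambda_0)$ are algebraic. Put $z_n=\alpha^n\ell(x_0)-\ell(x_n)$. If $\ell$ vanishes on $W^+$ and on $W^-$, then $H(z_n)=o(n)$.*

*Proof.* Time reversal replaces $z_n$ by $-\alpha^{-n}z_n\circ\sigma^{-n}$, so we may assume $|\alpha|>1$. We have
$$z_n=\sum_{0\le k<n}\alpha^{n-1-k}\ell(\lambda_k),\qquad z_{m+n}=\alpha^nz_m+z_n\circ\sigma^m .$$
So $H(z_n)$ is subadditive and $h=\lim H(z_n)/n$ exists. By Liouville's inequality, distinct values of $z_m$ differ by at least $e^{-cm}$ for some constant $c$.

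Since $\ell$ vanishes on $W^+$, the variable $\ell(x_0)$ is $\mathcal F_0$-measurable up to a null set. Moreover
$$z_m=\alpha^m\ell(x_0)-\alpha^{-n}z_n\circ\sigma^m+O(|\alpha|^{-n}).$$
Take $n=Cm$ with $C$ a large fixed integer. Then $\mathcal F_0$ and $z_n\circ\sigma^m$ determine $z_m$, and hence $z_{m+n}$. By Lemma 3.2,
$$H(z_{m+n})\le H(z_{m+n}\mid\mathcal F_0)+o(m)\le H(z_n)+o(m).$$
Thus $(C+1)h\le Ch$, and $h=0$. ∎

## 4. The main argument

Fix a digit process in $G$ with base $A$, and a nilmanifold $X=N/\Lambda$. Let $\psi_n:G\to N$, $n\ge0$, be homomorphisms of the form
$$\psi_n=\sum_{\beta\in\mathcal B}\beta^nP_\beta(n),$$
where $\mathcal B\subset\mathbb C^\times$ is finite and the $P_\beta$ are polynomials whose coefficients are complex matrices.

A *horizontal character* is a homomorphism $\ell:N\to\mathbb R$ with $\ell(\Lambda)\subset\mathbb Z$. A *clock* is an integer sequence of the form
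$$j(n)=\tau n+c\log n+c'\log\log n+O(1),\qquad \tau,c,c'\in\mathbb R,\quad\tau\ne0.$$
The difference of two clocks is bounded or tends to $\pm\infty$. We ignore finitely many initial terms in all averages.

**Proposition 4.1.** *Assume that*

- (a) *no ratio of two distinct eigenvalues of $A$, or of two distinct elements of $\mathcal B$, is a root of unity;*
- (b) *$\beta^p\ne\alpha^q$ whenever $\beta\in\mathcal B$, $|\beta|>1$, $\alpha$ is an eigenvalue of $A$, $p\ge1$ and $q\in\mathbb Z$;*
- (c) *for every horizontal character $\ell\ne0$ there is $v\in W^+\cup W^-$ with $\limsup_n|\ell\psi_n(v)|^{1/n}>1$.*

*Let $y\in X$, let $(c_n)$ be a bounded complex sequence, let $j$ be a clock and let $g\in L^\infty(\Omega)$. Then for every $f\in C(X)$ of mean zero, almost surely*
$$\frac1M\sum_{n<M}c_n\,g(\sigma^{j(n)}\omega)\,f(\psi_n(x_0)y)\longrightarrow0.\tag{4.1}$$

In §§4.1–4.4 we write $W=W^+$ and assume that $\limsup_n\|\psi_n(v)\|^{1/n}>1$ for some $v\in W$. The reduction to this case is made in §4.5.

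### 4.1. Renormalization

The Jordan form of $A$ gives an expansion
$$\psi_nA^{-k}|_W=\sum_i\beta_i^n\alpha_i^{-k}P_i(n,k),$$
with distinct pairs $(\alpha_i,\beta_i)$, non-zero polynomials $P_i$, and $|\alpha_i|>1$. Put
$$\theta=\max_i\frac{\log|\beta_i|}{\log|\alpha_i|}>0.$$
For each $i$ attaining the maximum, let $n^{r_i}u^{s_i}$ be the lexicographically leading monomial of $P_i(n,\theta n+u)$, ordered first by the degree in $n$. We distinguish two cases. The second occurs only in the presence of Jordan blocks or non-constant $P_\beta$.

*Case 1: all $r_i$ are zero.* Let $I$ be the set of maximizing indices. Put $\delta=0$ and $\Sigma=\{0\}$, and define $D_i(t)=P_i(n,\theta n-t)$, which does not depend on $n$.

*Case 2: some $r_i$ is positive.* Let $(\kappa,\kappa')$ be the lexicographic maximum of $(r_i,s_i)/\log|\alpha_i|$, so that $\kappa>0$. Let $I$ be the set of indices attaining it. Put $\Sigma=\mathbb R$ and
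$$\delta(n)=\kappa\log n+\kappa'\log\log n$$
for real $n\geq3$, with $\delta(n)=0$ otherwise. Let $D_i(t)$ be the constant polynomial equal to $\kappa^{s_i}$ times the coefficient of $n^{r_i}u^{s_i}$.

Consider the group $\mathbb R\times(S^1)^I$, written multiplicatively, with coordinates $t$ and $\zeta_i$. Define
$$\mathsf a=\bigl(1,(\alpha_i/|\alpha_i|)\bigr),\quad\mathsf b=\bigl(\theta,(\beta_i/|\beta_i|)\bigr),\quad\mathsf h^s=(s,1),\quad\gamma_{n,k}=\mathsf b^n\mathsf a^{-k}\mathsf h^{\delta(n)},$$
and
$$\phi_\gamma=\sum_{i\in I}\zeta_i(\gamma)\,|\alpha_i|^{t(\gamma)}D_i(t(\gamma)).$$
Substituting $k=\theta n+\delta(n)-t$ in the expansion gives, in both cases,
$$\psi_nA^{-k}|_W-\phi_{\gamma_{n,k}}\longrightarrow0\quad\text{as }n\to\infty\text{ with }t(\gamma_{n,k})\text{ bounded}.\tag{4.2}$$

Let $\Gamma_0$ be the closure of $\langle\mathsf a,\mathsf b\rangle$, and let $\Gamma$ be the closure of $\Gamma_0\mathsf h^\Sigma$. Each of $\mathsf a$ and $\mathsf b$ generates a discrete cocompact subgroup of $\Gamma$. Write $Q_0=\Gamma_0/\langle\mathsf b\rangle$ and $Q=\Gamma/\langle\mathsf b\rangle$.

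**Lemma 4.2.**

1. *For $\gamma\in\Gamma$, the map $\phi_\gamma$ is a homomorphism $W\to N$, and $\phi_{\gamma\mathsf a}=\phi_\gamma A$.*
2. *There are a one-parameter subgroup $(\mathsf e^s)$ of $\Gamma$ and a finite-dimensional space $\mathcal E$ of real-analytic functions on $\mathbb R$, containing no non-zero constant, such that the coordinates of $s\mapsto\phi_{\gamma\mathsf e^s}(w)$ lie in $\mathcal E$ for all $\gamma\in\Gamma$ and $w\in W$. In Case 2 one can take $\mathsf e^s=\mathsf h^s$, and we do so.*

*Proof.* (1) Consider the accumulation points of $\mathsf b^n\mathsf h^{\delta(n)}$, as $n\to+\infty$, in the compact group $\Gamma/\langle\mathsf a\rangle$. Since $\delta(n+1)-\delta(n)\to0$, they form a $\Gamma_0$-invariant set. Its image in $\Gamma/\Gamma_0$ is the set of accumulation points of $\mathsf h^{\delta(n)}$, which is the whole quotient. So every $\gamma\in\Gamma$ is a limit of elements $\gamma_{n,k}$ with $n\to\infty$, and both assertions follow from (4.2).

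(2) The homomorphism $\chi_i=\zeta_i|\alpha_i|^t:\Gamma\to\mathbb C^\times$ sends $\mathsf a$ to $\alpha_i$ and $\mathsf b$ to $\beta_i$. It suffices that every $\chi_i$ be non-trivial on $(\mathsf e^s)$. Indeed, the coordinates in question are then combinations of finitely many fixed functions $s^de^{zs}$ with $z\ne0$.

In Case 2 this holds for $\mathsf h^s$. In Case 1, the subgroup $\Gamma^\circ\langle\mathsf a\rangle$ has finite index in $\Gamma$, so $\Gamma^\circ$ contains some $\mathsf b^p\mathsf a^{-q}$ with $p\ge1$. By (b), no $\chi_i$ is trivial on $\Gamma^\circ$. Hence a generic one-parameter subgroup works. ∎

The next lemma uses an elementary fact.

**(Z)** On a compact abelian Lie group, a non-trivial combination, with vector coefficients, of characters whose pairwise ratios have infinite order is non-zero almost everywhere.

Indeed, these characters are distinct on the identity component, so the combination is a non-zero analytic function on every component.

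**Lemma 4.3.** *For $\nu$-almost every $w$, Haar-almost every $\gamma\in\Gamma_0$, and every $L>0$, we have, as $S\to\infty$,*
$$\sup_{r\in\Sigma}\#\bigl\{n\in\mathbb Z:\ 0\le t(\mathsf b^n\gamma\mathsf h^r)\le S,\ \|\phi_{\mathsf b^n\gamma\mathsf h^r}(w)\|\le L\bigr\}=o(S).$$

*Proof.* Let $K$ be the proper subspace of $W$ on which all the polynomials $D_i$ vanish identically. Fix $w\in W\setminus K$, and put
$$v_\beta(t)=\sum_{i\in I:\ \beta_i=\beta}\zeta_i(\gamma)D_i(t)w .$$
If $i\ne i'$ and $\beta_i=\beta_{i'}$, then $\zeta_i/\zeta_{i'}$ is a character of $Q_0$ with value $\alpha_i/\alpha_{i'}$ at $\mathsf a$. By (a) and (Z), for almost every $\gamma$ some polynomial $v_\beta$ is non-zero. Fix such a $\gamma$.

With $t=t(\mathsf b^n\gamma\mathsf h^r)$, we have
$$\phi_{\mathsf b^n\gamma\mathsf h^r}(w)=\sum_\beta(\beta/|\beta|)^n|\beta|^{t/\theta}v_\beta(t)=\varrho^{t/\theta}t^d\bigl(p(n)+o(1)\bigr)$$
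as $t\to+\infty$, uniformly in $n$ and $r$. Here $\varrho>1$ is the largest $|\beta|$ with $v_\beta\neq0$, and $d$ is the largest degree of a $v_\beta$ with $|\beta|=\varrho$. The sequence $p(n)$ is a non-trivial combination of the sequences $(\beta/\varrho)^n$ with $|\beta|=\varrho$, and it does not depend on $r$.

Apply (a) and (Z) to the compact group generated by the tuple $(\beta/\varrho)_{|\beta|=\varrho}$. The rotation by this tuple is uniquely ergodic, so the upper Banach density of $\{n:\|p(n)\|\le\epsilon\}$ tends to zero with $\epsilon$. This proves the estimate for $w\notin K$.

It follows that $K=\bigcap_{\gamma\in\Gamma}\ker\phi_\gamma$. By Lemma 4.2, $K$ is therefore a connected $A$-invariant subgroup, and Lemma 3.1 gives $\nu(K)=0$. ∎

### 4.2. An ergodic estimate

Let $\mathcal K$ be a compact metric space. Call a function $\Phi$ on $\Omega\times\mathcal K$ *regular* if it is bounded and measurable and the functions $\Phi(\omega,\cdot)$ are equicontinuous. By the Arzelà–Ascoli theorem, such a function is a uniform limit of finite sums of products $g(\omega)u(\cdot)$. Here $g$ is bounded, and $u$ can be taken from any set spanning a dense subspace of $C(\mathcal K)$.

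**Lemma 4.4.** *Let $\Phi\ge0$ be regular on $\Omega\times Q$, and put*
$$\Phi^*(\omega,\gamma)=\sup_{r\in\Sigma}\int_0^1\Phi(\omega,\gamma\mathsf h^r\mathsf e^s)\,ds .$$
*Then, with a constant $C$ independent of $\Phi$,*
$$\mathbb E\limsup_{M\to\infty}\frac1M\sum_{0\le m<M}\Phi\bigl(\sigma^m\omega,\mathsf a^{-m}\mathsf h^{\delta(m/\theta)}\bigr)\le C\int_{Q_0}\mathbb E\,\Phi^*(\cdot,\gamma)\,d\gamma .$$

*Proof.* Almost surely, the limit
$$\overline\Phi(\omega,\gamma)=\lim_{M\to\infty}\frac1M\sum_{0\le m<M}\Phi(\sigma^m\omega,\mathsf a^{-m}\gamma)$$
exists uniformly in $\gamma\in Q$. It is enough to check this when $\Phi$ is a function of $\omega$ times a character. In that case it is Birkhoff's theorem for the product of $\sigma$ with a rotation. Since the powers of $\mathsf a$ are dense in $Q_0$, dominated convergence gives
$$\mathbb E\,\overline\Phi(\cdot,1)=\int_{Q_0}\mathbb E\,\Phi(\cdot,\gamma)\,d\gamma.\tag{4.3}$$
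In Case 1 we have $Q=Q_0$, and the lemma follows from the invariance of Haar measure.

In Case 2, for each $\epsilon>0$ we have
$$\delta(m/\theta)=\delta(M/\theta)+\kappa\log(m/M)+o(1)$$
uniformly for $\epsilon M\le m\le M$. Cut $[0,M)$ into intervals of length a small fixed multiple of $M$. This shows that the average in the statement equals
$$\int_0^1\overline\Phi\bigl(\omega,\mathsf h^{\delta(M/\theta)+\kappa\log u}\bigr)\,du+o(1).$$
The variable $\kappa\log u$ has density $\kappa^{-1}e^{s/\kappa}$ on $s<0$. So the integral is at most
$$C\sup_r\int_0^1\overline\Phi(\omega,\mathsf h^{r+s})\,ds\le C\,\overline{\Phi^*}(\omega,1).$$
Now apply (4.3) to the regular function $\Phi^*$. ∎

### 4.3. Changing the clock

For a uniformly bounded sequence of random variables, define the seminorm
$$[\![Y_n]\!]=\mathbb E\limsup_{M\to\infty}\Bigl|\frac1M\sum_{n<M}Y_n\Bigr|.$$
We record three facts.

**(i)** For every clock $j$, we have $[\![\,|g|\circ\sigma^{j(n)}]\!]\le C_j\|g\|_1$. This follows from Birkhoff's theorem, because $j(n)=O(n)$ and $j$ takes each value a bounded number of times.

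**(ii)** Let $j$ be a clock with $\tau>0$, and let $L,R\ge0$ be integers. If $Y_n$ is $\mathcal F_{j(n)+L}$-measurable for large $n$, then
$$[\![Y_n-\mathbb E(Y_n\mid\mathcal F_{j(n)-R})]\!]=0.$$
Indeed, two of these differences are orthogonal once their indices are more than a fixed distance apart. The averages therefore have second moment $O(1/M)$. They tend to zero almost surely along the squares, and then along all integers by boundedness.

**(iii)** Put $k(n)=\lfloor\theta n+\delta(n)\rfloor$, $\xi_n=\psi_n(x_0)y$ and $F_n=f(\xi_n)$. Then
$$\lim_{L\to\infty}\ \sup_n\ \sup_{k\ge k(n)+L}\|F_n-\mathbb E(F_n\mid\mathcal F_k)\|_\infty=0 .$$
To see this, note that by (3.1), two sequences in the same atom of $\mathcal F_k$, with $k\ge0$, satisfy
$$\xi_n'=\psi_nA^{-k}(x_k'x_k^{-1})\,\xi_n.\tag{4.4}$$
The element $x_k'x_k^{-1}$ is bounded, and it lies in $W$ for almost every conditionally independent pair. The maps $\psi_nA^{-k(n)}|_W$ are bounded by (4.2), and $A^{-L}|_W\to0$. The claim follows from the uniform continuity of $f$.

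Call a sequence of random variables $(C_n)$ *predictable* if $|C_n|\le1$ and, for each $R$, the variable $C_n$ is $\mathcal F_{k(n)-R}$-measurable for all large $n$.

**Lemma 4.5.** *To prove (4.1) for a given $f$, it suffices to show that*
$$[\![C_n\,(g\circ\sigma^{k(n)})\,F_n]\!]=0\tag{4.5}$$
*whenever $(C_n)$ is predictable, $|g|\le1$, and $g$ is $\mathcal F_L$-measurable for some $L$.*

*Proof.* By (i), we may assume in (4.1) that $g$ is $\mathcal F_L$-measurable and that $|g|,|c_n|\le1$.

If $j-k$ is bounded, split the sum according to the value $d$ of $j(n)-k(n)$, and apply (4.5) to each $g\circ\sigma^d$.

If $j-k\to-\infty$, the sequence $c_n\,g\circ\sigma^{j(n)}$ is predictable. Apply (4.5) with the constant function $1$ in place of $g$.

Suppose finally that $j-k\to+\infty$. We pass to the tail $\sigma$-algebra, as Derrien and Lesigne do in [DL]. Fix $R$. By (iii), $F_n$ is within $o(1)$ of an $\mathcal F_{j(n)-R}$-measurable variable. So (ii) allows us to replace $g$ by $\mathbb E(g\mid\mathcal F_{-R})$. Let $R\to\infty$. By reverse martingale convergence and (i), we may replace $g$ by $g_\infty=\mathbb E(g\mid\bigcap_k\mathcal F_k)$. The sequence $c_n\,g_\infty\circ\sigma^{j(n)}$ is predictable, and we conclude as in the previous case. ∎

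### 4.4. The Cauchy–Schwarz argument

**Lemma 4.6.** *Suppose that the centre $Z$ of $N$ is one-dimensional, and that $f(zx)=\chi(z)f(x)$ for a non-trivial character $\chi$ of $Z$. Suppose that the conclusion of Proposition 4.1 holds on $N/Z\Lambda$. Then (4.5) holds.*

*Proof.* Normalize so that $|f|\le1$, and write $Y_n=C_n(g\circ\sigma^{k(n)})F_n$.

*Step 1: descent to the base.* For $R\ge1$, $\gamma\in\Gamma$ and $x\in X$, put
$$E_R(\omega,\gamma,x)=\int g(\sigma^R\omega')\,f\bigl(\phi_\gamma(w(\omega,\omega'))x\bigr)\,d\mathbb P_\omega(\omega'),$$
$$\Phi_R(\omega,\gamma)=\int_X|E_R(\omega,\gamma,x)|^2\,dm_X(x).$$
Fix $R$ and write $m=k(n)-R$, so that $t(\gamma_{n,m})\in[R,R+1)$. Stationarity, (4.4) and (4.2) give
$$\mathbb E(Y_n\mid\mathcal F_m)=C_nE_R(\sigma^m\omega,\gamma_{n,m},\xi_n)+o(1).$$
By (ii), (iii) and the Cauchy–Schwarz inequality, almost surely
$$\Bigl|\frac1M\sum_{n<M}Y_n\Bigr|^2\le\frac1M\sum_{n<M}|E_R(\sigma^m\omega,\gamma_{n,m},\xi_n)|^2+o(1).$$

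The function $|E_R|^2$ is $Z$-invariant in $x$. Hence $|E_R|^2-\Phi_R$ is a regular function on
$$\Omega\times\bigl(\{\gamma\in\Gamma:R\le t(\gamma)\le R+1\}\times N/Z\Lambda\bigr),$$
with mean zero in the last variable. Approximate it uniformly by finite sums of products $g'(\omega)u(\gamma)f'(x)$ with $f'$ of mean zero. To each product apply the hypothesis, with the clock $k-R$ and the weights $u(\gamma_{n,m})$. We obtain that, almost surely, for every $R$,
$$\Bigl|\frac1M\sum_{n<M}Y_n\Bigr|^2\le\frac1M\sum_{n<M}\Phi_R\bigl(\sigma^{k(n)-R}\omega,\gamma_{n,k(n)-R}\bigr)+o(1).\tag{4.6}$$

*Step 2: averaging over $R$.* Choose a continuous function $\eta$ with $\mathbf 1_{[0,1]}\le\eta\le\mathbf 1_{[-1,2]}$. For an integer $S\ge1$, define a regular function on $\Omega\times Q$ by
$$\Phi(\omega,\gamma)=\frac1S\sum_{R=1}^S\sum_{n\in\mathbb Z}\eta\bigl(t(\mathsf b^n\gamma)-R\bigr)\,\Phi_R(\omega,\mathsf b^n\gamma).$$
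Average (4.6) over $1\le R\le S$, and group the terms by the value of $m=k(n)-R$. For large $M$ we have $m<2\theta M$. Also $\delta(n)-\delta(m/\theta)\to0$. All terms are non-negative, so Lemma 4.4 gives
$$[\![Y_n]\!]^2\le C\int_{Q_0}\mathbb E\,\Phi^*(\cdot,\gamma)\,d\gamma.\tag{4.7}$$
Here and below, the constants do not depend on $S$.

*Step 3: decay.* Put
$$\rho(h)=\int_Xf(hx)\overline{f(x)}\,dm_X(x),\qquad J(\gamma,w)=\Bigl|\int_0^1\rho\bigl(\phi_{\gamma\mathsf e^s}(w)\bigr)\,ds\Bigr|.$$
Since $\phi_\gamma$ is a homomorphism, expanding the square gives
$$\Phi_R(\omega,\gamma)=\iint g(\sigma^R\omega')\overline{g(\sigma^R\omega'')}\,\rho\bigl(\phi_\gamma(w(\omega'',\omega'))\bigr)\,d\mathbb P_\omega(\omega')\,d\mathbb P_\omega(\omega'').$$
The weights do not depend on $\gamma$. Hence
$$\int_0^1\Phi_R(\omega,\gamma\mathsf e^s)\,ds\le\iint J\bigl(\gamma,w(\omega'',\omega')\bigr)\,d\mathbb P_\omega(\omega')\,d\mathbb P_\omega(\omega'').$$
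In the definition of $\Phi^*$, bound $\eta$ by the indicator of a fixed larger interval, so that the cutoff does not depend on $s$. Inserting the last inequality in (4.7), we find
$$[\![Y_n]\!]^2\le C\int_{Q_0}\int\ \sup_{r\in\Sigma}\ \frac1S\sum_{n:\ -C\le t(\mathsf b^n\gamma\mathsf h^r)\le S+C}J(\mathsf b^n\gamma\mathsf h^r,w)\ d\nu(w)\,d\gamma .$$

The integrand is bounded independently of $S$. By Lemmas 4.2(2) and A.2, $J(\gamma,w)\to0$ as $\|\phi_\gamma(w)\|\to\infty$. By Lemma 4.3, the integrand therefore tends to zero almost everywhere as $S\to\infty$. Hence $[\![Y_n]\!]=0$. ∎

### 4.5. Proof of the key proposition

*Proof of Proposition 4.1.* We argue by induction on $\dim X$, for all digit processes simultaneously. The case of a point is trivial. Assumptions (a)–(c) pass to quotient nilmanifolds.

The centre $Z$ of $N$ is rational, so the torus $Z/(Z\cap\Lambda)$ acts on $X$. By Fejér approximation, we may assume that $f(zx)=\chi(z)f(x)$ for a character $\chi$ of this torus. If $\ker\chi$ has positive dimension, then $f$ descends to a nilmanifold of smaller dimension and we are done. Otherwise $\dim Z=1$ and $\chi$ is non-trivial.

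The nilmanifold $X$ has a non-zero horizontal character. By (c), the sequence $\psi_n$ grows exponentially on $W^+$ or on $W^-$. The statement is unchanged if we reverse the process and replace $j$ by $-j$. So we may assume the growth occurs on $W^+$. Lemmas 4.5 and 4.6 now finish the proof. ∎

## 5. Proof of the main theorems

*Proof of Theorem 1.1.* Choose $q\geq1$ so that no ratio of two distinct eigenvalues of $A_1=A^q$, or of $B_1=B^q$, is a root of unity. Let $\mu'$ be one of the finitely many $A_1$-ergodic components of $\mu$. Lift the natural extension of $(X,\mu',A_1)$ to a bounded Borel fundamental domain in $N$. This gives a digit process in $G=N$, with base $A_1$ and digits in $\Lambda$.

Fix $0\le r<q$ and put $\psi_n=B^{qn+r}$. Assumptions (a) and (b) of Proposition 4.1 hold. We check (c).

Suppose that (c) fails for a horizontal character $\ell\ne0$. Let $V=N/[N,N]$, with its rational structure. Let $\mathcal L$ be the space of complex linear forms on $V$ that vanish on the images of $W^+$ and $W^-$. This space is $A_1$-invariant.

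The forms $\ell\psi_n$ span a non-zero rational $B_1$-invariant space $\mathcal M$. If $\ell'\in\mathcal M\otimes\mathbb C$ and $v\in W^\pm$, then $\limsup_n|\ell'B_1^nv|^{1/n}\le1$. Hence every eigenform of $B_1$ in $\mathcal M\otimes\mathbb C$ whose eigenvalue has modulus greater than one belongs to $\mathcal L$.

We claim that $\mathcal L$ contains an eigenform $\ell_*$ of $A_1$, with algebraic coefficients, whose eigenvalue $\alpha$ either has modulus different from one or is a root of unity.

- Suppose that $A$ is hyperbolic on $T$. By assumption (1) and Kronecker's theorem, $B_1$ has an eigenvalue of modulus greater than one on $\mathcal M$. So $\mathcal L$ contains a non-zero form with algebraic coefficients. Take $\ell_*$ in the span of its $A_1$-orbit.
- Suppose that $B$ is expanding on $T$. A minimal non-zero rational $B_1$-invariant subspace of $\mathcal M$ is spanned over $\mathbb C$ by eigenforms, so it lies in $\mathcal L$. Apply Kronecker's theorem to $A_1$ on the rational $A_1$-invariant space that it generates.

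If $A$ and $B$ commute, both constructions allow us to take $\ell_*$ to be an eigenform of $B_1$ as well.

Let $V_0$ be the real span of the rational vectors in $\ker\ell_*$. It defines a non-trivial $A_1$-invariant factor torus $T'$, with Lie algebra $V'=V/V_0$. In the commuting case $T'$ is also $B_1$-invariant. The form $\ell_*$ is injective on the rational points of $V'$. So the minimal polynomial of $\alpha$ annihilates $A_1$ on $V'$, and $A_1$ is diagonalizable there.

We show that $\mu'$ has zero entropy on $T'$. If $\alpha$ is a root of unity, then $A_1$ has finite order on $T'$ and this is clear. Otherwise Lemma 3.3, applied to $\ell_*$, gives $H(z_n)=o(n)$.

Let $\bar x_k$ be the image of $x_k$ in $V'$. The value of $\ell_*$ at the lattice vector $A_1^n\bar x_0-\bar x_n$ is $z_n$, so $z_n$ determines this vector. Let $\mathcal R$ be a finite partition that determines $\bar x_0$ up to distance $\eta$. If two sequences have the same $z_n$ and lie in the same atom of $\mathcal R$, the difference $v$ of their values of $\bar x_0$ satisfies $\|v\|\le\eta$ and $\|A_1^nv\|\le C$. By diagonalizability,
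$$\|A_1^jv\|\le C\eta+Ce^{-c(n-j)}\qquad(0\le j\le n).$$

Let $\mathcal Q$ be a finite partition of $T'$ with null boundaries, and let $\epsilon>0$. For $\eta$ small enough, (F) gives
$$H\bigl(\mathcal Q(\bar x_0),\dots,\mathcal Q(\bar x_{n-1})\bigr)\le H(z_n)+H(\mathcal R)+\epsilon n+O(1).$$
Such partitions exist with arbitrarily small diameter, so the entropy on $T'$ is zero. This contradicts the hypothesis on $\mu$, and (c) is proved.

Now let $u,f\in C(X)$, with $f$ of mean zero. Apply Proposition 4.1 with $y=\Lambda$, $c_n=1$, $j(n)=n$ and $g=u(A^rx_0\Lambda)$. Summing over $r$, and letting $\mu'$ range over the ergodic components, we get
$$\frac1M\sum_{n<M}u(A^nx)f(B^nx)\longrightarrow0$$
for $\mu$-almost every $x$. Birkhoff's theorem handles constant $f$. The theorem follows by taking countable dense families of $u$ and $f$. ∎

*Proof of Corollary 1.2.* For $f\in C(X)$, invariance gives $\int f\,d\mu=\int\frac1M\sum_{n<M}f\circ B^n\,d\mu$. By Theorem 1.1, the right side tends to $\int f\,dm_X$. ∎

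*Proof of Theorem 1.3.* The natural extension of $\mu$ is a digit process in $G=\mathbb R$ with base $a$ and values in $[0,1)$. Here $\mathcal F_0=\mathcal P_0$, and $H(\lambda_0\mid\mathcal P_0)>0$. Since $\lambda_0=\lfloor ax_0\rfloor$, the variable $x_0$ is not $\mathcal F_0$-measurable. Thus $W^+=\mathbb R$.

Write $u(m)=F(\exp(mv)y)$, and consider the flow
$$\varphi_t(x,r)=(\exp(tv)x,\ r+t)$$
on $X\times\mathbb R/\mathbb Z$. The closure of an orbit of a nilflow is a nilmanifold, in which the orbit is equidistributed; this is a special case of Ratner's theorem [Ra]. Let $X'$ be the orbit closure of $(y,0)$. No non-zero horizontal character of $X'$ vanishes on the generator of the flow.

Proposition 4.1 therefore applies to the homomorphisms $s\mapsto\varphi_{b^ns}$. It shows that $\varphi_{b^ns}(y,0)$ is equidistributed in $X'$ for $\mu$-almost every $s$.

The function $\widetilde F(x,r)=F(\exp(-\{r\}v)x)$ is bounded, and it is continuous outside the $m_{X'}$-null set $\{r=0\}$. It satisfies $\widetilde F(\varphi_t(y,0))=u(\lfloor t\rfloor)$. Hence both limits in the theorem equal $\int\widetilde F\,dm_{X'}$. ∎

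## Appendix A. Decay of matrix coefficients

Let $f$, $Z$ and $\rho$ be as in Lemma 4.6. The first lemma is a special case of a theorem of Howe and Moore [HM]. We include a proof by Mautner's argument.

**Lemma A.1.** *We have $\rho(h)\to0$ as $h\to\infty$ in $N/Z$.*

*Proof.* Let $U$ be the unitary representation of $N$ on the functions in $L^2(X)$ with the same central character as $f$. Then $\rho(h)=\langle f,U(h)f\rangle$. Suppose that $h_j\to\infty$ modulo $Z$ and that $U(h_j)f\to f_\infty$ weakly. We must show that $f_\infty=0$.

The operators $\operatorname{Ad}(h_j)$ are unbounded. Along a subsequence, choose $v_j\to0$ with $\operatorname{Ad}(h_j)v_j\to v\ne0$. Passing to the weak limit in
$$U\bigl(\exp(s\operatorname{Ad}(h_j)v_j)\bigr)U(h_j)f=U(h_j)U(\exp sv_j)f$$
shows that $f_\infty$ is fixed by $\exp(\mathbb Rv)$.

If $v$ is not central, repeat the argument with $f_\infty$ in place of $f$ and with $h_j=\exp(jv)$. The new vector $\lim(\operatorname{Ad}(h_j)-1)v_j$ lies in $[v,\operatorname{Lie}(N)]$, so it is deeper in the lower central series. After finitely many steps we reach a non-zero central vector. As $\dim Z=1$, the group $Z$ then fixes $f_\infty$, and so $f_\infty=0$. ∎

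The second lemma adds oscillation in the central direction. Estimates of this type on tori appear in [LS, Lemma 5.5] and [H1, §3].

**Lemma A.2.** *Let $\mathcal E$ be a finite-dimensional space of real-analytic functions on $\mathbb R$ containing no non-zero constant. For curves $c:\mathbb R\to N$ with coordinates in $\mathcal E$,*
$$\int_0^1\rho(c(s))\,ds\longrightarrow0\qquad\text{as }\|c\|:=\sup_{0\le s\le1}\|c(s)\|\to\infty.$$

*Proof.* Let $\|c_j\|\to\infty$. It is enough to prove convergence along a subsequence. Split $c_j$ into its central component and its component $c_j'$ in a fixed linear complement of $Z$. Then
$$\rho(c_j(s))=e^{ip_j(s)}\rho(c_j'(s)),$$
where $p_j\in\mathcal E$ is a fixed non-zero multiple of the central coordinate.

If $\|c_j'\|\to\infty$, we may assume that $c_j'/\|c_j'\|$ converges to a non-zero analytic curve. Then $c_j'(s)\to\infty$ for all but finitely many $s\in[0,1]$. Lemma A.1 and dominated convergence give the result.

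Otherwise we may assume that $c_j'$ converges, that $\|p_j\|\to\infty$, and that $p_j/\|p_j\|$ converges in $C^2[0,1]$ to some non-zero $p\in\mathcal E$. Since $p$ is not constant, $p'$ has finitely many zeros in $[0,1]$. On any closed interval avoiding them, integration by parts gives $\int e^{ip_j}\to0$. Hence $e^{ip_j}\to0$ weakly in $L^2[0,1]$. Since $\rho\circ c_j'$ converges uniformly, the integral tends to zero. ∎
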